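\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}

\title[Logarithmically supercritical waves]{A Dini condition for global regularity of logarithmically supercritical wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the defocusing equation $\pt^2u-\Delta_{\R^3}u+u^5\log(2+u^2)=0$ has a global smooth solution for all smooth initial data, with no assumption of symmetry or smallness. This was known for radial data, and for general data when the logarithm is replaced by a small power of an iterated logarithm. More generally, we allow any factor of logarithmic growth that satisfies a Dini type condition, and we obtain a uniform pointwise bound and scattering. The proof combines a weighted pointwise iteration based on the fundamental solution with an induction on scales, carried out in Lorentz frames where the local energy is small.
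\end{abstract}

\maketitle

\section{Introduction}

The study of large solutions of the defocusing Cauchy problem
\begin{equation}\label{nlw}
\begin{cases}
\Box u+f(u)=0,\\
u(0,x)=u_0,\quad u_t(0,x)=u_1,
\end{cases}
\end{equation}
where $u:I\times\R^3\to\R$ and $\Box=\pt^2-\Delta$, goes back to J\"orgens \cite{Jo}. With $F(s)=\int_0^sf$, the energy
\[
E=\int_{\R^3}\Big(\frac12u_t^2+\frac12|\nabla u|^2+F(u)\Big)dx
\]
is conserved. J\"orgens proved global regularity for nonlinearities growing like $|u|^p$ with $p<5$. At the energy critical power $f(u)=u^5$, global regularity is due to Rauch \cite{Ra} for small energy, to Struwe \cite{St} for radial data, and to Grillakis \cite{Gr} in general. See also Shatah--Struwe \cite{SS}.

In this paper, we consider nonlinearities beyond the critical power,
\begin{equation}\label{nonlin}
f(u)=u^5g(|u|),
\end{equation}
where $g$ increases slowly to infinity. The model case is $g(s)=\log(2+s^2)$.

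\subsection{Results for related model problems}

\subsubsection{Slightly supercritical equations with symmetry}
The model case was introduced by Tao \cite{Tao07}, who proved global regularity for radial data. His proof refines an argument of Ginibre--Soffer--Velo \cite{GSV}, in which the radial Sobolev inequality turns the Morawetz estimate into an $L^8_{t,x}$ bound. Shih \cite{Shih} extended the radial result to $g(s)=\log^\alpha(2+s^2)$ with $\alpha\le4/3$. Bulut--Dodson \cite{BD} treated a logarithmically supercritical equation under a partial symmetry assumption.

\subsubsection{Slightly supercritical equations without symmetry}
For general data, Tao \cite{Tao06} bounded the space-time norms of solutions of the critical equation by an exponential of a power of the energy. Building on that work, Roy \cite{Roy} proved global regularity for
\[
g(s)=\log^c\big(\log(10+s^2)\big),\qquad 0<c<8/225 .
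\]
To our knowledge, the problem for general data has remained open for Tao's equation, and even for $g(s)=\log^\alpha(2+s^2)$ with any $\alpha>0$.

For pure powers $p=5+\epsilon$, Colombo--Haffter \cite{CH} proved global regularity when $\epsilon$ is small depending on the size of the data. On the other hand, Tao \cite{Tao16} constructed defocusing systems of any supercritical power whose solutions blow up.

\subsubsection{The John problem}
A borderline question of the same kind arises at small amplitude. John \cite{John} found that $1+\sqrt2$ is the critical power for small solutions of $\Box u=|u|^p$. For $\Box u=|u|^{1+\sqrt2}\mu(|u|)$, Wang--Zhang \cite{WZ} showed, under mild assumptions on $\mu$, that small data global existence is decided by the convergence of $\int_0^1\mu^{1+\sqrt2}(\lambda)\,d\lambda/\lambda$. They iterate weighted pointwise bounds through the explicit fundamental solution. Each logarithmic scale contributes one term of the Dini integral, and a primitive $A$ of that integral measures how far the solution can get. We adapt this scheme to large amplitudes and small scales.

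\subsection{The expected condition}
The following discussion is heuristic. Suppose that $u$ becomes singular at some point. Let $\eta_k$ be the energy flux through the backward light cone from that point, at distance about $R=2^{-k}$ from it. Then $\sum\eta_k\le E$.

If the amplitude at that distance is at most a power of $1/R$, we can freeze $g$ at $G=g(1/R)$. The equation becomes the quintic equation for $G^{1/4}u$, which is perturbative when $G\cdot(\text{energy})^2\ll1$. The energy inside the cone need not be small. However, the dilation identity forces most of it to travel almost along the generators of the cone. Near each point there is therefore a Lorentz frame in which the energy is only about $\sqrt{E\eta_k}$. So we expect that a singularity requires $g(2^k)E\eta_k\gtrsim1$ for all large $k$, and hence $\sum_k1/g(2^k)\les E^2$. This suggests that global regularity follows from the Dini type condition
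\begin{equation}\label{dini}
\int_2^\infty\frac{ds}{s\,g(s)}=\infty .
\end{equation}
In \cite{WZ} each scale adds to the size of the solution, and existence needs a convergent integral. Here each scale costs energy, and regularity needs a divergent one.

\subsection{Our results}
Throughout the paper, $f\in C^\infty(\R)$ has the form \eqref{nonlin}, where
\begin{equation}\label{g-cond}
\begin{gathered}
g:[0,\infty)\to(0,\infty)\ \text{is nondecreasing},\\
g(s^2)\le C_0\,g(s)\quad\text{for }s\ge2 .
\end{gathered}
\end{equation}
We set
\begin{equation}\label{def-A}
A(M)=\int_2^{\max(M,2)}\frac{ds}{s\,g(s)} .
\end{equation}

\begin{thm}[Global regularity]\label{global-thm}
Assume \eqref{g-cond} and \eqref{dini}. Then for any $u_0,u_1\in C^\infty(\R^3)$, the problem \eqref{nlw} has a unique global solution $u\in C^\infty(\R\times\R^3)$. In particular, this holds for
\[
\Box u+u^5\log(2+u^2)=0 .
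\]
\end{thm}

\begin{thm}[Uniform bound and scattering]\label{bound-thm}
In the setting of Theorem \ref{global-thm}, suppose that $E<\infty$, and that the free wave with data $(u_0,u_1)$ is bounded by $N$ on $\R\times\R^3$. Then $u$ is bounded, and
\begin{equation}\label{eq-bound}
A\big(\|u\|_{L^\infty(\R\times\R^3)}\big)\le A\big(C(1+N+E)^{60}\big)+C(1+E)^2,
\end{equation}
where $C$ depends only on $g$. Moreover $u\in L^4(\R;L^{12})$, and $u$ scatters in $\dot H^1\times L^2$ as $t\to\pm\infty$.
\end{thm}

\begin{remark}
The assumptions of Theorem \ref{bound-thm} hold for smooth data in $(\dot H^1\cap\dot H^2)\times H^1$. For $g(s)=\log(2+s^2)$, the bound reads
\[
\|u\|_{L^\infty}\le(2+N+E)^{\exp(C(1+E)^2)} .
\]
For the critical equation, $g\equiv1$, it reads $\|u\|_{L^\infty}\le C(1+N+E)^{60}e^{C(1+E)^2}$.
\end{remark}

\begin{remark}
The theorems also cover $g(s)=\log(2+s^2)\log\log(10+s^2)$, and the analogous products with any number of iterated logarithms. We do not claim that \eqref{dini} is necessary. In particular, we do not recover Shih's radial result in the range $1<\alpha\le4/3$.
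\end{remark}

The proof estimates $u$ at the vertex of a light cone. In Section \ref{sec-scale}, we compare the flux at each scale with the corresponding increment of $A$. If $u$ is too large at the vertex, there is then a scale $R$ at which $g(1/R)E\eta$ is small. In Section \ref{sec-iter}, a weighted pointwise iteration shows that such a scale forces $|u|\le1/R$ at the vertex, provided that $|u|$ is at most a power of $1/R$ at distance about $R$. That proviso is a real difficulty, because much smaller bubbles could be present. We verify it in Section \ref{sec-ind} by applying the estimate being proved to smaller, boosted cones, which have very little energy.

Apart from the scheme of \cite{WZ}, we use several classical ideas. The combination of Kirchhoff's formula with the energy flux goes back to \cite{Jo,Ra,St,Gr}, and the dilation identity is used as in \cite{St,Gr,SS}. Pigeonholing the flux to obtain quantitative bounds appears in \cite{Tao06}. Our induction is in the spirit of Bourgain's induction on energy \cite{Bo}, and Lorentz transformations were used to lower the energy by Kenig--Merle \cite{KM}. The scattering argument in Section \ref{sec-scat} follows Bahouri--Shatah \cite{BS} and Bahouri--G\'erard \cite{BG}.

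Our estimates are weakest for narrow, highly boosted wave packets. We doubt that such packets can persist over many scales, but we cannot exclude them. Without them one would expect the criterion $g(1/R)\eta^2\ll1$, which leads to the following conjecture.

\begin{conjecture}
Theorem \ref{global-thm} remains true when \eqref{dini} is replaced by $\int_2^\infty s^{-1}g(s)^{-1/2}ds=\infty$.
\end{conjecture}

\subsection*{Notation}
\begin{itemize}
\item We write $a\les b$ if $a\le Cb$ with $C$ depending only on $g$, and $a\sim b$ if $a\les b\les a$.
\item For $X,Y\in\R^{1+3}$ we set $\la X,Y\ra=X^0Y^0-\vec X\cdot\vec Y$. We write $\Gamma=\{X:X^0\ge|\vec X|\}$ and $e_0=(1,0)$.
\item $B_\si=\{y\in\R^3:|y|\le\si\}$ and $K_h=\{(t,x):|x|\le t\le h\}$.
\end{itemize}

\section{Preliminary}\label{pre}

We first record what we need about the nonlinearity.

\begin{lem}\label{lem-g}
Assume \eqref{g-cond}.
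\begin{itemize}
\item[(1)] For each $\nu>0$, we have $g(\lambda s)\le C_\nu\lambda^\nu g(s)$ for all $\lambda\ge1$ and $s\ge0$.
\item[(2)] $6F(s)\le sf(s)\les F(s)$ and $s^6\les F(s)$.
\item[(3)] $|f(s)|\les g(|s|)^{1/6}F(s)^{5/6}$, $|f|\les F^{5/6}+F$, and $s^2+|f(s)|\les1+F(s)$.
\end{itemize}
\end{lem}

\begin{proof}
Iterating \eqref{g-cond}, we see that $g(\lambda)$ grows at most like a power of $\log\lambda$. With $q=\max(\lambda,s,2)$, we have $g(\lambda s)\le g(q^2)\le C_0g(q)$. Since $g(s)\ge g(0)>0$, this gives (1). By monotonicity and (1),
\[
s^6g(|s|)\les s^6g(|s|/2)\les F(s)\le\tfrac16s^6g(|s|).
\]
Both (2) and (3) follow.
\end{proof}

The equation is invariant under translations and time reversal. It will be convenient to put the vertex of a cone at the origin and its Cauchy data on the base $t=h$. So let $u$ be a smooth solution of $\Box u+f(u)=0$ on $K_h$, and let $u^0$ be the free wave on $K_h$ with the same Cauchy data at $t=h$. For $z=(t,x)\in K_h$, put
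\[
\xi(y)=(|y|,y),\qquad v_z(y)=u(z+\xi(y)),\qquad |y|\le h-t .
\]
Kirchhoff's formula reads
\begin{equation}\label{kir}
u(z)=u^0(z)-\frac1{4\pi}\int_{|y|\le h-t}f(v_z(y))\frac{dy}{|y|} .
\end{equation}
Recall that the measure $dy/|y|$ on the light cone is Lorentz invariant.

The energy-momentum tensor is
\[
Q(X,Y)=(Xu)(Yu)-\tfrac12\la X,Y\ra(u_t^2-|\nabla u|^2)+\la X,Y\ra F(u).
\]
It is divergence free, and
\begin{equation}\label{dec}
Q(X,Y)\ge\la X,Y\ra F(u)\ge0\qquad\text{for }X,Y\in\Gamma .
\end{equation}
For a constant vector $X$ and $t\le\si\le h$, the divergence theorem gives two expressions for the flux of $X$:
\begin{equation}\label{flux}
\begin{split}
\Phi(X;z,\si)&:=\int_{|y|\le\si-t}Q(X,\xi(y))\big(z+\xi(y)\big)\frac{dy}{|y|}\\
&=\int_{|y-x|\le\si-t}Q(X,e_0)(\si,y)\,dy .
\end{split}
\end{equation}
We call $\Phi(e_0;0,h)$ the energy of $K_h$. If it is at most $E$, then \eqref{flux} with $X=e_0$ yields
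\begin{equation}\label{flux-E}
\int_{|y|\le h-t}\Big(\frac12|\nabla v_z|^2+F(v_z)\Big)dy\le E\qquad\text{for all }z\in K_h .
\end{equation}

Let $S=(t,x)$ be the dilation vector field, which takes values in $\Gamma$ on $K_h$. Define
\[
\Theta(\si)=\int_{B_\si}Q(S,e_0)(\si,y)\,dy,\qquad
q(r)=\int_{\mathbb S^2}\big(\partial_r(rv_0(r\omega))\big)^2d\omega,
\]
where $v_0$ is $v_z$ for $z=0$.

\begin{lem}[Dilation estimates]\label{lem-dil}
For $0<\si\le h$,
\begin{equation}\label{dil}
\Theta(\si)\le2\int_0^\si r\,q(r)\,dr .
\end{equation}
Moreover, if $z=(t,x)\in K_\si$ and $x=|x|e$ with $e\in\mathbb S^2$, then
\begin{equation}\label{dil2}
\frac t4\int_{|y|\le\si-t}F(v_z)\Big|\frac y{|y|}-e\Big|^2dy\le\Phi(z;z,\si)\le\Theta(\si).
\end{equation}
In the middle term, the first argument $z$ is regarded as a constant vector.
\end{lem}

\begin{proof}
The current $J_\mu=Q(S,\partial_\mu)+u\partial_\mu u$ satisfies $\partial^\mu J_\mu=4F(u)-uf(u)\le0$. Its flux through the lateral boundary of $K_\si$ is
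\[
\int_{B_\si}\big(r(\partial_rv_0)^2+v_0\partial_rv_0\big)dy=\int_0^\si rq(r)\,dr-\frac12\int_{|y|=\si}u^2(\si,y)\,dS .
\]
On the base, put $w=u_t+\si^{-1}y\cdot\nabla u$. An integration by parts gives
\[
\int_{B_\si}uu_t\,dy=\int_{B_\si}\Big(uw+\frac{3u^2}{2\si}\Big)dy-\frac12\int_{|y|=\si}u^2\,dS .
\]
The two surface terms cancel in the divergence theorem, so
\[
\Theta(\si)+\int_{B_\si}\Big(uw+\frac{3u^2}{2\si}\Big)dy\le\int_0^\si rq(r)\,dr .
\]
Since
\[
Q(S,e_0)=\frac\si2\big(w^2+|\nabla u|^2-(\si^{-1}y\cdot\nabla u)^2\big)+\si F(u)\ge\frac\si2w^2,
\]
we have $uw\ge-\frac12Q(S,e_0)-u^2/\si$. This proves \eqref{dil}.

On the ball $|y-x|\le\si-t$ at time $\si$, we have $S-z\in\Gamma$, and hence $Q(z,e_0)\le Q(S,e_0)$ by \eqref{dec}. With \eqref{flux}, this gives the second inequality in \eqref{dil2}. The first follows from \eqref{dec} and
\[
t-x\cdot\omega\ge\frac t2(1-e\cdot\omega)=\frac t4|\omega-e|^2,\qquad\omega\in\mathbb S^2 .\qedhere
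\]
\end{proof}

Thus, when $\Theta$ is small, the potential energy on the cone from $z$ concentrates near one direction. The next lemma turns this into bounds for the integral in \eqref{kir}.

\begin{lem}\label{lem-shell}
Let $\Sigma\subset\{\rho/2\le|y|\le\rho\}$ be measurable, let $e\in\mathbb S^2$, and put $\vartheta=|y/|y|-e|$. Suppose that $g(|v|)\le H$ on $\Sigma$, and that
\[
\int_\Sigma F(v)\,dy\le E,\qquad\int_\Sigma F(v)\vartheta^2dy\le b .
\]
Then $I=\int_\Sigma|f(v)|\,dy/|y|$ satisfies
\begin{equation}\label{shell}
I\les(Hb)^{1/6}E^{2/3}\rho^{-1/2},\qquad I\les(Hb\rho)^{1/2}\sup_\Sigma|v|^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\theta>0$. By Lemma \ref{lem-g} (3) and H\"older's inequality, the region $\vartheta\ge\theta$ contributes at most a constant times
\[
\rho^{-1}H^{1/6}b^{5/6}\Big(\int_{\Sigma\cap\{\vartheta\ge\theta\}}\vartheta^{-10}dy\Big)^{1/6}\les H^{1/6}b^{5/6}\rho^{-1/2}\theta^{-4/3}.
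\]
The region $\vartheta\le\theta$ has volume $\les\rho^3\theta^2$. With $\mu=\sup_\Sigma|v|$, it contributes at most a constant times
\[
\min\big(H^{1/6}E^{5/6}\rho^{-1/2}\theta^{1/3},\ H\mu^5\rho^2\theta^2\big).
\]
The choice $\theta^2=b/E$ gives the first bound. The choice $\theta^2=(b/H)^{1/2}\rho^{-3/2}\mu^{-3}$ gives the second.
\end{proof}

\section{Global regularity: proof of Theorem \ref{global-thm}}\label{sec-global}

Let $D\ge2$. We say that a smooth solution $u$ on $K_h$ is \emph{$(E,D)$-admissible} if
\[
D^{-1}\le h\le1,\qquad D^{-1}\le E\le D,\qquad \sup_{K_{h/2}}|u^0|\le D,
\]
and the energy of $K_h$ is at most $E$. Both theorems rest on the following estimate, which does not use \eqref{dini}.

\begin{prop}\label{main-prop}
Assume \eqref{g-cond}. There exist $D_*$ and $C_*$, depending only on $g$, such that every $(E,D)$-admissible solution with $D\ge D_*$ satisfies
\begin{equation}\label{main}
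A(|u(0,0)|)\le A(D^{20})+C_*E^2 .
\end{equation}
\end{prop}

We prove this in Section \ref{sec-vertex}. Let us first deduce Theorem \ref{global-thm} and the bound \eqref{eq-bound}.

Let $u$ be a smooth solution of \eqref{nlw} on $[0,T)\times\R^3$, with $E$ and $N$ finite. By \eqref{flux}, applied to large cones in both time directions, the energy is conserved. Fix $(t_0,x_0)$ with $0<t_0<T$.

Suppose first that $t_0^2f(N+1)\le1$. Then Kirchhoff's formula and a continuity argument on the backward cone give $|u(t_0,x_0)|\le N+1$.

Otherwise $t_0\gtrsim(1+N)^{-3}$, by Lemma \ref{lem-g} (1). Consider
\[
\tilde u(t,x)=u(t_0-t,x_0+x)\quad\text{on }K_h,\qquad h=\min(t_0,1).
\]
If $t_0\le1$, then $|\tilde u^0|\le N$. If $t_0>1$, we compare the Kirchhoff formulas based at the original times $0$ and $t_0-1$. At a point of $K_{1/2}$, they show that $\tilde u^0$ differs from the original free wave by the part of the Kirchhoff integral over a subset of $\{|y|\ge1/2\}$. Since $|f|\les F^{5/6}+F$, H\"older's inequality and \eqref{flux-E} give
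\[
|\tilde u^0|\le N+C(E^{5/6}+E)\quad\text{on }K_{1/2}.
\]
In both cases $\tilde u$ is $(1+E,D)$-admissible with $D=C(1+N+E)^3\ge D_*$. Proposition \ref{main-prop} now gives \eqref{eq-bound} on $[0,T)\times\R^3$. By \eqref{dini}, $A(M)\to\infty$ as $M\to\infty$, so $u$ is bounded there.

For data in $C_c^\infty$, both $E$ and $N$ are finite. A smooth solution with such data exists locally and can be continued as long as it stays bounded \cite[Chapter I, Theorem 5.1]{So}. It is therefore global, in both time directions. General smooth data reduce to this case by finite speed of propagation and uniqueness in light cones. This proves Theorem \ref{global-thm} and \eqref{eq-bound}. \qed

\section{The bound at the vertex}\label{sec-vertex}

We fix
\[
\de=\frac1{48},\qquad\psi(s)=\max(s^{-\de},s).
\]

\subsection{Choice of the scale}\label{sec-scale}
We first distribute the flux among the dyadic scales.

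\begin{lem}\label{lem-scale}
Let $u$ be $(E,D)$-admissible. For integers $k\ge0$, put
\[
R_k=2^{-k}D^{-20},\qquad\eta_k=\sup_{0<\si\le h}\frac{\Theta(\si)}{\si\,\psi(\si/R_k)} .
\]
Then $\sum_k\eta_k\le C_1E$, where $C_1$ depends only on $g$.
\end{lem}

\begin{proof}
Let $r_1=D^{-5}\le h/2$. We claim that $\int_0^{r_1}q\,dr\les E$. An integration by parts gives
\[
\int_0^{r_1}q\,dr=\int_{B_{r_1}}(\partial_rv_0)^2dy+r_1\int_{\mathbb S^2}v_0^2(r_1\omega)\,d\omega .
\]
The first term is at most $2E$. Since $v_0^2\les1+F(v_0)$, there is $r_2\in[h/2,h]$ with
\[
\int_{\mathbb S^2}v_0^2(r_2\omega)\,d\omega\les1+Eh^{-3}\les D^4 .
\]
By the Cauchy--Schwarz inequality,
\[
r_1|v_0(r_1\omega)-v_0(r_2\omega)|^2\le\int_{r_1}^{r_2}(\partial_rv_0)^2r^2dr .
\]
So the second term is $\les E+r_1D^4\le2E$, and the claim follows.

For $r\le\si$ and any $R>0$, we have $r/(\si\psi(\si/R))\le\min(r/R,R/r)^\de$. We use this with \eqref{dil} when $\si\le r_1$. When $\si\ge r_1$, we use $\Theta(\si)\le2\si E$, which holds because $2\si e_0-S\in\Gamma$ on the base of $K_\si$. Therefore
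\[
\eta_k\le2\int_0^{r_1}\min\Big(\frac r{R_k},\frac{R_k}r\Big)^\de q(r)\,dr+\frac{2ER_k}{r_1}.
\]
Summing in $k$ completes the proof.
\end{proof}

\subsection{Iteration toward the vertex}\label{sec-iter}
We now show that a single scale with small flux controls the solution at the vertex.

\begin{prop}\label{prop-reg}
There exist $\ka\in(0,1)$ and $D_1$, depending only on $g$, with the following property. Let $u$ be $(E,D)$-admissible with $D\ge D_1$. Let $0<R\le D^{-20}$, and put
\[
G=g(1/R),\qquad\eta=\frac\ka{GE}.
\]
Suppose that
\begin{gather}
\Theta(\si)\le\eta\,\si\,\psi(\si/R)\qquad\text{for }0<\si\le h,\label{quiet}\\
|u|\le R^{-81}\qquad\text{on }K_h\cap\{R/2\le t\le2R\}.\label{crude}
\end{gather}
Then $|u(0,0)|\le1/R$.
\end{prop}

\begin{proof}
Implicit constants in this proof do not depend on $\ka$. Put $\Lambda=R^{-81}$ and $m=(E/R)^{1/2}$. We have $D\le R^{-1/20}$. By \eqref{g-cond} and Lemma \ref{lem-g} (1), for $D_1$ large,
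\begin{equation}\label{sizes}
g(\Lambda)\le C_0^7G,\qquad G\le R^{-1/20},\qquad R^{-19/40}\le m\le R^{-21/40}.
\end{equation}
A bar will denote division by $R$, so that $\bar t=t/R$. We claim that
\begin{equation}\label{ansatz}
|u(t,x)|<W(t):=m\,\bar t^{\,-3/8}(1-\bar t)^{-1/2}\qquad\text{on }K_h\cap\{0<t<R\}.
\end{equation}

Suppose not. Since $W\to\infty$ at both ends of $(0,R)$, there is a largest $t\in(0,R)$ such that $|u(z)|=W(t)$ at some $z=(t,x)\in K_h$. Then $|u|\le W(t')$ at all times $t'\in[t,R)$. We estimate the integral in \eqref{kir} at this point $z$.

Let $\Omega$ be the set of $y$ for which $t+|y|\ge2R$ and $|v_z(y)|>\Lambda$. On $\Omega$ we have $|y|\ge R$ and $|f(v_z)|\les F(v_z)/\Lambda$. So $\Omega$ contributes $\les E/(\Lambda R)$, which is at most $1$ for $D_1$ large.

For $y\notin\Omega$ and $t'=t+|y|$, we have
\begin{equation}\label{g-size}
g(|v_z(y)|)\les G\max(1,R/t')^\de .
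\end{equation}
Indeed, if $t'\ge R/2$, then $|v_z(y)|\le\Lambda$ by \eqref{crude} and the definition of $\Omega$. If $t'\le R/2$, then $|v_z(y)|\le W(t')\le R^{-1}(R/t')$, and Lemma \ref{lem-g} (1) applies.

For $\rho\in2^{\mathbb Z}R$, let $I_\rho$ be the integral of $|f(v_z)|/|y|$ over
\[
\Sigma_\rho=\{\rho/2<|y|\le\min(\rho,h-t)\}\setminus\Omega,
\]
and put $\si=t+\rho$. By \eqref{flux-E}, \eqref{dil2}, \eqref{quiet} and \eqref{g-size}, Lemma \ref{lem-shell} applies on $\Sigma_\rho$ with
\[
H\sim G\max(1,1/\bar\si)^\de,\qquad b=4\eta\,\bar\si\,\psi(\bar\si)/\bar t .
\]
This is also valid when $\si>h$, because $s\psi(s)$ is increasing. With $\chi(s)=\max(s^{1-2\de},s^2)$, we have $Hb\les\ka\chi(\bar\si)/(E\bar t)$. Hence \eqref{shell} becomes
\begin{align}
I_\rho&\les\ka^{1/6}m\,\bar\rho^{\,-1/2}\big(\chi(\bar\si)/\bar t\,\big)^{1/6},\label{far}\\
I_\rho&\les\ka^{1/2}m^{-1}\bar\rho^{\,1/2}\big(\chi(\bar\si)/\bar t\,\big)^{1/2}\sup_{\Sigma_\rho}|v_z|^2 .\label{near}
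\end{align}
We show that
\begin{equation}\label{sum}
\sum_\rho I_\rho\les\ka^{1/6}W(t).
\end{equation}

\emph{Case 1: $\bar t\ge1/2$.} Put $\ell=(1-\bar t)/2$, so that $W(t)\sim m\ell^{-1/2}$. If $\bar\rho\le\ell$, then $\bar\si\sim1$ and $|v_z|\les W(t)$ on $\Sigma_\rho$. By \eqref{near},
\[
\sum_{\bar\rho\le\ell}I_\rho\les\ka^{1/2}m^{-1}\ell^{1/2}W(t)^2\les\ka^{1/2}W(t).
\]
For the remaining shells, \eqref{far} gives
\[
\sum_{\bar\rho>\ell}I_\rho\les\ka^{1/6}m\sum_{\bar\rho>\ell}\bar\rho^{\,-1/2}(1+\bar\rho)^{1/3}\les\ka^{1/6}W(t).
\]

\emph{Case 2: $\bar t<1/2$.} Now $W(t)\sim m\bar t^{\,-3/8}$. Also $|v_z|\les m\bar\si^{-3/8}$ on $\Sigma_\rho$ whenever $\bar\rho\le1/4$.

If $\bar\rho\le\min(\bar t,1/4)$, then $\bar\si\sim\bar t$, and \eqref{near} gives $I_\rho\les\ka^{1/2}m\,\bar t^{\,-3/4-\de}\bar\rho^{\,1/2}$. These terms sum to $\les\ka^{1/2}m\,\bar t^{\,-1/4-\de}$.

If $\bar t<\bar\rho\le1/4$, then $\bar\si\sim\bar\rho$, and \eqref{near} and \eqref{far} give, respectively,
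\[
I_\rho\les\ka^{1/2}m\,\bar\rho^{\,1/4-\de}\,\bar t^{\,-1/2},\qquad
I_\rho\les\ka^{1/6}m\,\bar\rho^{\,-(1+\de)/3}\,\bar t^{\,-1/6}.
\]
Their geometric mean with weights $5/8$ and $3/8$ yields
\[
I_\rho\les\ka^{1/6}m\,\bar\rho^{\,1/32-3\de/4}\,\bar t^{\,-3/8}=\ka^{1/6}m\,\bar\rho^{\,1/64}\,\bar t^{\,-3/8}.
\]
These terms sum to $\les\ka^{1/6}m\,\bar t^{\,-3/8}$.

If $\bar\rho>1/4$, then $\bar\si\sim\bar\rho$, and \eqref{far} gives $I_\rho\les\ka^{1/6}m\,\bar\rho^{\,-1/6}\bar t^{\,-1/6}$. These terms sum to $\les\ka^{1/6}m\,\bar t^{\,-1/6}$. This proves \eqref{sum}.

Since $z\in K_{h/2}$, we conclude from \eqref{kir} that
\[
W(t)=|u(z)|\le D+1+C\ka^{1/6}W(t).
\]
We now fix $\ka$ so that $C\ka^{1/6}\le1/2$. By \eqref{sizes}, $D+1\le m/4\le W(t)/4$ for $D_1$ large. This is a contradiction, and \eqref{ansatz} follows.

Finally, we apply \eqref{kir} at the vertex. For $|y|\le R/2$, \eqref{ansatz} and Lemma \ref{lem-g} (1) give
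\[
|f(v_0)|\les Gm^5(R/|y|)^{15/8+\de},
\]
and $15/8+\de<2$. For $|y|\ge R/2$, we separate the sets $|v_0|\le\Lambda$ and $|v_0|>\Lambda$, and use Lemma \ref{lem-g}, H\"older's inequality and \eqref{flux-E}. Altogether, by \eqref{sizes},
\[
|u(0,0)|\les D+Gm^5R^2+G^{1/6}E^{5/6}R^{-1/2}+\frac E{\Lambda R}\les R^{-27/40}.
\]
Hence $|u(0,0)|\le1/R$ for $D_1$ large.
\end{proof}

\subsection{Induction procedure}\label{sec-ind}
We can now prove Proposition \ref{main-prop}, with
\[
C_*=C_1/\ka .
\]
The constant $D_*\ge D_1$ will be taken large depending only on $g$, $\ka$ and $C_1$, and hence only on $g$.

Fix an arbitrary $M_*>0$, and consider only solutions with $\sup_{K_h}|u|\le M_*$. For these, \eqref{main} is trivial when $D\ge M_*$. By a finite downward induction, it suffices to prove \eqref{main} for a given $D\ge D_*$, assuming that it holds for all $(E',D')$-admissible solutions in this class with $D'\ge2D$. None of the constants depends on $M_*$.

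Let $u$ be $(E,D)$-admissible, put $M=|u(0,0)|$, and suppose that \eqref{main} fails. Then $M>D^{20}$. By the monotonicity of $g$ and Lemma \ref{lem-scale},
\[
\sum_{k:\,1/R_k<M}\frac1{g(1/R_k)}\ge A(M)-A(D^{20})>\frac{C_1E^2}\ka\ge\frac E\ka\sum_k\eta_k .
\]
So there is a scale $R=R_k$ with $1/R<M$ and $\eta_k\le\eta=\ka/(GE)$, where $G=g(1/R)$. This is \eqref{quiet}. If we prove \eqref{crude}, then Proposition \ref{prop-reg} gives $M\le1/R$, which is a contradiction.

Let $z=(t,x)\in K_h$ with $R/2\le t\le2R$. We prove that $|u(z)|\le R^{-81}$ in three steps.

\emph{Step 1: a frame with small energy.} By \eqref{dil2} and \eqref{quiet},
\[
\Phi(z/t;z,4R)\le\Theta(4R)/t\le32\eta .
\]
Also $\Phi(e_0;z,4R)\le E$. Put
\[
\epsilon=(\eta/E)^{1/2},\qquad Y=z/t+\epsilon^2e_0,\qquad X=\la Y,Y\ra^{-1/2}Y .
\]
Since $|x|\le t$, we have $\la Y,Y\ra\ge2\epsilon^2+\epsilon^4$. Thus $X$ is a future timelike unit vector. As $\Phi$ is linear in its first argument,
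\begin{equation}\label{small-E}
\Phi(X;z,4R)\le\frac{33\eta}\epsilon=33\Big(\frac\ka G\Big)^{1/2}=:E' .
\end{equation}
Moreover, by \eqref{sizes}, for $D_*$ large,
\[
X^0\le1+\epsilon^{-1}=1+E(G/\ka)^{1/2}\le\frac1{4R}.
\]
Since $X^0-|\vec X|=(X^0+|\vec X|)^{-1}$, it follows that
\begin{equation}\label{compare}
2R\,\zeta^0\le\la\zeta,X\ra\le\frac{\zeta^0}{2R}\qquad\text{for }\zeta\in\Gamma .
\end{equation}

\emph{Step 2: the boosted cone is admissible.} Let $\mathcal L$ be a Lorentz boost with $\mathcal Le_0=X$. Put $h'=R^2$ and
\[
K'=z+\mathcal LK_{h'}=\{z+\zeta:\zeta\in\Gamma,\ \la\zeta,X\ra\le R^2\}.
\]
By \eqref{compare}, $K'\subset K_{3R}\subset K_{h/2}$. The function $\tilde u(\zeta)=u(z+\mathcal L\zeta)$ solves the same equation on $K_{h'}$, and $|\tilde u|\le M_*$.

By the Lorentz invariance of $dy/|y|$, the energy of $\tilde u$ on $K_{h'}$ is the flux of $X$ through the lateral boundary of $K'$. The integrand of this flux is nonnegative, so the energy is at most $E'$ by \eqref{small-E}.

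Next let $\zeta\in K_{h'/2}$ and $z'=(t',x')=z+\mathcal L\zeta$. Subtracting the formulas \eqref{kir} for $\tilde u$ and for $u$, we get
\[
\tilde u^0(\zeta)=u^0(z')-\frac1{4\pi}\int_{|y|\le h-t',\ z'+\xi(y)\notin K'}f(v_{z'}(y))\frac{dy}{|y|}.
\]
In the domain of integration, $\la\xi(y),X\ra\ge R^2/2$, and so $|y|\ge R^3$ by \eqref{compare}. Using $|f|\les1+F$, $h\le1$ and \eqref{flux-E}, we obtain
\[
|\tilde u^0(\zeta)|\le D+CR^{-3}(1+E)\le R^{-4}
\]
for $D_*$ large. Since $g(0)\le G\le R^{-1/20}$, we also have $R^4\le E'\le R^{-4}$. Hence $\tilde u$ is $(E',D')$-admissible with $D'=R^{-4}\ge2D$.

\emph{Step 3: conclusion.} The induction hypothesis gives
\[
A(|u(z)|)\le A(R^{-80})+C_*E'^2=A(R^{-80})+\frac{33^2C_1}G .
\]
On the other hand, by \eqref{def-A} and \eqref{sizes},
\[
A(R^{-81})-A(R^{-80})\ge\frac{\log(1/R)}{g(R^{-81})}\ge\frac{\log(1/R)}{C_0^7G}.
\]
For $D_*$ large, $\log(1/R)\ge33^2C_0^7C_1$. Therefore $|u(z)|\le R^{-81}$. This proves \eqref{crude} and completes the proof of Proposition \ref{main-prop}. \qed

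\section{Scattering: proof of Theorem \ref{bound-thm}}\label{sec-scat}

The bound \eqref{eq-bound} was proved in Section \ref{sec-global}, so only the last assertion remains. By time reversal, it suffices to consider $t\to+\infty$. In this section, constants may also depend on $\|u\|_{L^\infty}$. In particular, $|f(u)|\le C|u|^5$.

We first show that
\begin{equation}\label{pot}
\|u(t)\|_{L^6}\to0\qquad\text{as }t\to\infty .
\end{equation}
Given $\epsilon>0$, choose $a>0$ so that the initial energy outside $B_a$ is at most $\epsilon$. By \eqref{flux}, the energy in $|x|\le t+a$ is nondecreasing. So the energy outside this region is at most $\epsilon$ for all $t\ge0$.

Now apply Lemma \ref{lem-dil} to $u(t-a,x)$, with $h$ arbitrarily large. By \eqref{flux-E}, $\nabla v_0\in L^2(\R^3)$ and $v_0\in L^6(\R^3)$. Hardy's inequality then gives $q\in L^1(0,\infty)$. By \eqref{dec} and \eqref{dil},
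\[
\int_{B_\si}F(u(\si-a,y))\,dy\le\frac{\Theta(\si)}\si\le\frac2\si\int_0^\si rq(r)\,dr\to0
\]
as $\si\to\infty$. Since $u^6\les F(u)$, \eqref{pot} follows.

Because $u\in L^\infty_t(L^6\cap L^\infty)$, the norm $Z(T')=\|u\|_{L^4([T,T'];L^{12})}$ is finite and continuous in $T'$. The Strichartz estimate \cite{GV}
\[
\|u\|_{L^4([T,T'];L^{12})}\le C\|\nabla_{t,x}u(T)\|_{L^2}+C\|\Box u\|_{L^1([T,T'];L^2)}
\]
and H\"older's inequality give
\[
Z(T')\le CE^{1/2}+C\sup_{t\ge T}\|u(t)\|_{L^6}\,Z(T')^4 .
\]
By \eqref{pot} and a continuity argument, $Z$ is bounded on $[T,\infty)$ when $T$ is large. Thus $u\in L^4([0,\infty);L^{12})$ and $f(u)\in L^1([0,\infty);L^2)$. By Duhamel's formula, there is a free wave $u^+$ of finite energy such that $\|\nabla_{t,x}(u-u^+)(t)\|_{L^2}\to0$ as $t\to\infty$. \qed

\end{document}
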